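\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Lam}{\Lambda}
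\newcommand{\Db}{\bar D}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\zc}{z_{\mathrm{cyc}}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Cl}{\mathrm{Cl}}

\newtheorem{thm}{Theorem}[subsection]
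\newtheorem*{thmA}{Theorem A}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\title{Ordinary Pseudorepresentations at All Eisenstein Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Eisenstein components of Hida Hecke algebras are universal ordinary pseudodeformation rings. There is no hypothesis on class groups, the level need not be minimal, the residual characters need not be distinct, and $p$ may be $2$ or $3$. For each set of ramified primes there is at most one exception. It occurs at $p=2$, where the kernel has order two and is detected by Jacobi's theta function. The proof uses the Iwasawa main conjecture and no patching.
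\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wake and Wang-Erickson \cite{WWE18} constructed a universal ordinary pseudodeformation ring, together with a surjection from it onto an Eisenstein component of Hida's Hecke algebra of tame level $N$. The main theorem of \cite{WWE17} says that this map is an isomorphism if an eigenspace $X_\theta$ of the plus part of a cyclotomic class group vanishes. That theorem also requires that $p\ge5$, that $p\nmid\varphi(N)$, that the character $\theta$ is primitive and is not $\omega^2$, and that the two residual characters differ on a decomposition group at $p$.

In this paper we remove all of these hypotheses. Let $p$ be any prime and let $\Sigma\subset S$ be finite sets of primes with $p\in\Sigma$. Let $\fH$ be an Eisenstein component of the Hecke algebra of level divisible by arbitrary powers of the primes in $S$, in which the operators $U_v$ for $v\in\Sigma$ are included and are units. Let $R$ be the corresponding universal ring for odd pseudorepresentations that are unramified outside $S$ and ordinary at $\Sigma$. The definitions are in \S\ref{ss:hecke} and \S\ref{ss:def}. The case $\Sigma=S$ covers Hida's usual Hecke algebra, of any tame level $N$, at any Eisenstein maximal ideal containing no $U_\ell$ with $\ell\mid N$. Call the component \emph{exceptional} if $p=2$, $\Sigma=S$, and both residual characters are trivial.

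\begin{thmA}
The natural surjection $\phi:R\to\fH$ is an isomorphism if and only if the component is not exceptional. In the exceptional case, with coefficients in $\Z_2$, the kernel of $\phi$ has order $2$.
\end{thmA}

In \cite{WWE17} the two rings are also complete intersections. That conclusion cannot be kept, because $\fH$ need not be Gorenstein \cite{Wak15}. Note also that at primes of $S\smallsetminus\Sigma$ we put no bound on the conductor.

For odd $p$, modularity of points and finiteness statements for ordinary pseudodeformation rings are due to Skinner--Wiles \cite{SW99} and Pan \cite{Pan22}. See \cite{DT26} for totally real fields and \cite{OAI26} for de Rham representations when $p=2$. These results do not control nilpotents or torsion in $R$. Integral statements have required conditions on class groups, Selmer groups or units. Examples are \cite{WWE17,BK13,Deo} and, for characters that agree at $p$, Maksoud's theorem \cite{Mak26}. Hsu, Pozzi and Wang-Erickson \cite{HPWE26} conjecture a fixed weight statement with no residual hypothesis, for $p\ge5$ and squarefree level. Theorem A is a $\Lam$-adic counterpart of its ordinary Eisenstein case.

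\subsection{Outline of the proof}
We describe the space of ordinary representations by equations and syzygies (\S\ref{s:ord}) and study the associated Koszul--Tate complex (\S\ref{s:coh}). Its invariant sections surject onto $R$. The locus where the ordinary line at $p$ is stable under the whole Galois group contributes the Eisenstein families. The complement of this locus is proper over $R$, and Grothendieck duality applies to it. Duality gives flatness once $R$ is known to be finite over the Iwasawa algebra $\Lam$. It also gives a numerical criterion that is not confined to complete intersections: a certain element $t$ of the cuspidal Hecke algebra must be a unit.

In \S\ref{s:siegel} we add an auxiliary prime to the level, so that a cuspidal family crosses an Eisenstein family in the simplest possible way. We evaluate $t$ at the crossing using Siegel units. Both forms of the main conjecture enter, one for the $p$-adic $L$-function and one for cyclotomic units. The second takes the place of the hypothesis $X_\theta=0$.

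\subsection{Sources of the method}
Our ordinary condition is that of Calegari--Specter \cite{CS19}; see also \cite{WWE18,HPWE26}. Calegari--Emerton \cite{CE05} rigidified reducible representations by a line that is not globally stable. Koszul complexes, good filtrations and the cohomology of the Borel subgroup were used for residually equal characters by Dasgupta, Kakde, Silliman and Wang \cite{DKSW}. The weight estimates for local cohomology follow Van den Bergh \cite{VdB91} and Teleman \cite{Tel00}. The numerical criterion is modelled on \cite{Wil95,dSRS97}. The twisted pairing is Ohta's \cite{Oht95}. For $p\ge5$, Fukaya and Kato \cite[\S9]{FK} identified an extension class in the Eisenstein quotient of cohomology with cyclotomic units.

\section{Background: Hecke algebras and Iwasawa theory}

\subsection{Hecke algebras}\label{ss:hecke}
Let $\cO\subset\overline\Q_p$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Our rings commute with finite extension of $\cO$, and we enlarge $\cO$ freely. Put $\bp=p$ for odd $p$ and $\bp=4$ for $p=2$. Let $\Gamma=1+\bp\Z_p$, $\Lam=\cO[[\Gamma]]$ and $Q=\mathrm{Frac}\,\Lam$. Write $G=G_{\Q,S}$ and $G_v=G_{\Q_v}$. Let $c$ be a complex conjugation, $\Fr_v$ an arithmetic Frobenius, and $\kappa$ the cyclotomic character. The action on roots of unity identifies $G^{\mathrm{ab}}$ with $\prod_{\ell\in S}\Z_\ell^\times$, which contains $\Gamma$.

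A \emph{residual datum} consists of sets $p\in\Sigma\subset S$, the pseudorepresentation $\Db$ of a sum of two characters $G\to\F^\times$ whose product is $-1$ at $c$, and unramified characters $\bar\alpha_v$ of $G_v$ for $v\in\Sigma$. Each $\bar\alpha_v$ is required to be the restriction of one of the two characters.

For $N$ with set of prime divisors $S$, consider the $\cO$-algebra of endomorphisms of $M_2(\Gamma_1(N))$ generated by $T_\ell,\langle\ell\rangle$ for $\ell\notin S$ and $U_v$ for $v\in\Sigma$. Let $\fH_N$ be the factor on which $T_\ell$ and $\ell\langle\ell\rangle$ reduce to the trace and determinant of $\Db$ at $\Fr_\ell$, and $U_v$ reduces to $\bar\alpha_v(\Fr_v)$. Put $\fH=\varprojlim\fH_N$. Define $\h$ in the same way using cusp forms.

We use the following facts \cite{Car86,Wil88,CE98}. The rings $\fH_N$ are reduced. If $f$ is an eigenform for $\fH_N$ and $v\in\Sigma$, then $\rho_f|_{G_v}$ has an unramified quotient on which $\Fr_v$ acts by the eigenvalue of $U_v$, and the two characters in $\rho_f|_{G_v}$ are distinct. Conversely, for $v\ne p$, every unramified quotient character of $\rho_f|_{G_v}$ comes from a $U_v$-eigenform with the same Galois representation.

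\subsection{Iwasawa theory}\label{ss:iw}
Let $M$ be an integer with set of prime divisors $S\smallsetminus\{p\}$. Let $\theta$ be an even character modulo $M\bp$ whose component $\theta_M$ modulo $M$ satisfies $\theta_M(p)\ne1$. Put $K_\infty=\Q(\mu_{Mp^\infty})$, and let $G_\infty\subset G$ be the subgroup fixing it. Let
\[
\Theta:\Gal(K_\infty/\Q)=(\Z/M\bp)^\times\times\Gamma\to\Lam^\times
\]
be the product of $\theta$ and the tautological character, and put $\chi=\kappa\Theta$. In Euler factors, characters are taken to be primitive. Fix $\sigma_0\in G_p$ with $\chi(\sigma_0)=\theta_M(p)$. Its existence shows that $\chi|_{G_p}$ is nontrivial modulo every height one prime $\q$ of $\Lam$.

Let $L_\theta\in\Lam[1/p]$ be the Kubota--Leopoldt series, whose value at a nontrivial finite order character $\epsilon$ of $\Gamma$ is $L(-1,\theta\epsilon)$. Let $\xi\in\Lam$ be the distinguished polynomial of
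\[
L_\theta\prod_{\ell\mid M}\bigl(1-\ell^2\Theta(\ell)\bigr).
\]
The continuous $G$-equivariant homomorphisms $G_\infty\to\Lam(\chi)$ form a reflexive module of rank one. It is therefore free; let $z_0$ be a generator. By inflation and restriction, $z_0$ is a basis of $H^1(G,\Lam_\q(\chi))$ for each $\q$. Kummer theory applied to the elements
\[
\sum_{a\in(\Z/Mp^r)^\times/\pm1}\Theta(a)\otimes(1-\zeta_{Mp^r}^a)
\]
gives a nonzero homomorphism $\zc=\xi'z_0$, with $\xi'\in\Lam$. Here and below, a cocycle with values in a $\Lam$-module is continuous with values in a finitely generated submodule.

\begin{prop}\label{p:iw}
Let $\q$ be a height one prime and $\cQ=Q/\Lam_\q$.
\begin{enumerate}
\item The kernel of $H^1(G,\cQ(\chi^{-1}))\to H^1(G_p,\cQ(\chi^{-1}))$ has length at most $\ord_\q\xi$.
\item The module $H^1(G,\cQ(\chi))/\cQ z_0$ has length at most $\ord_\q\xi'$.
\end{enumerate}
\end{prop}

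\begin{proof}
Suppose that $p\notin\q$, and let $\Cl$ be the unramified Iwasawa module of $K_\infty$. The main conjecture holds for all $p$ \cite{MW84,Wil90,Gre92}. Its first form says that $\Hom_G(\Cl,\cQ(\chi^{-1}))$ has length $\ord_\q L_\theta$. Allowing ramification at $\ell\mid M$ adds at most $\ord_\q(1-\ell^2\Theta(\ell))$, which proves (1).

The second form says that the length of $(\Cl\otimes\Lam_\q(\Theta))_G$ is the $\q$-adic valuation of the index of the primitive cyclotomic unit class in $\Lam_\q z_0$. The module in (2) embeds in $H^2(G,\Lam_\q(\chi))$. By Poitou--Tate duality, the length of this group is at most that of $(\Cl\otimes\Lam_\q(\Theta))_G$ plus those of the local groups $H^2$. The local group is zero at $p$ and is $\Lam_\q/(1-\Theta(\ell))$ at $\ell\mid M$. By the distribution relation, $\zc$ is $\prod_{\ell\mid M}(1-\Theta(\ell))$ times the primitive class. This proves (2).

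Now let $\q=(\varpi)$, with residue field $k$. A class in $H^1(G,k(\chi^{\pm1}))$ that is trivial at $p$ restricts to a homomorphism on $G_\infty$ unramified outside $M$. Its image is finite, because $\Cl$ is finitely generated over $\Z_p$ \cite{FW79} and only finitely many primes of $K_\infty$ divide $M$. The image is stable under $\chi(\Gamma)$, so it is zero, and the class is zero. This proves (1). It also shows that $H^1(G,k(\chi))$ embeds in the line $H^1(G_p,k(\chi))$. Hence the module in (2) vanishes.
\end{proof}

\begin{lem}\label{l:aux}
Let $\bar\chi:G\to\F^\times$ satisfy $\bar\chi(c)=-1$. After enlarging $S$ and $\cO$, we can choose $M$, $\theta$ and a prime $\q_0$ with $\Lam/\q_0=\cO$ such that $\chi$ lifts $\bar\chi$, $\ord_{\q_0}\xi=1$, $\ord_{\q_0}\xi'=0$, and $M$ has a prime divisor $\ell_0\ge5$.
\end{lem}

\begin{proof}
Choose a prime $\ell\equiv1\bmod 2p$ modulo which $p$ is not a $p$-th power. Let $\theta$ be the Teichm\"uller lift of $\bar\chi\bar\kappa^{-1}$ times a character of order $p$ and conductor $\ell$. Then $\theta$ is even and $\theta_M(p)\ne1$. There are infinitely many primes of $\Lam$ modulo which $\kappa^2\Theta$ has finite order. Choose one, $\q_0$, not containing $\xi\xi'$, and enlarge $\cO$ so that $\Lam/\q_0=\cO$. Now multiply $M$ by a new prime $\ell_0\ge5$ with $\ell_0^2\Theta(\ell_0)\equiv1\bmod\q_0$. Up to units, this multiplies $\xi$ by $1-\ell_0^2\Theta(\ell_0)$ and $\xi'$ by $1-\Theta(\ell_0)$. The first factor has a simple zero at $\q_0$, and the second is $1-\ell_0^{-2}$ there.
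\end{proof}

\subsection{Modular curves}\label{ss:curves}
Take $M$ as in Lemma \ref{l:aux}. For $r\ge2$ let $Y_r/\Q$ classify $(E,e_1,e_2,P)$, where $e_1,e_2$ is a basis of $E[M]$ and $P$ has exact order $p^r$. Let $X_r$ be its compactification. Correspondences act by push-forward on the geometric cohomology $H^1(Y_r,\cO(1))$. Let $[a]$ multiply the level structure by $a$, and let $U$ send $E$ to the sum of its quotients by subgroups of order $p$ not contained in $\langle P\rangle$. Put $\psi(j)=\zeta_M^{-j}\in\cO$.

Let $\tilde H_r$ be the summand of $H^1(Y_r,\cO(1))$ on which $U$ is invertible and the automorphism $n_j:e_1\mapsto e_1+je_2$ acts by $\psi(j)$. Define $H_r$ in the same way using $X_r$. The Hecke eigensystems in $\tilde H_r$ are those of ordinary forms of weight two. The Eichler--Shimura relation reads $T_\ell=\Fr_\ell+\ell[\ell]\Fr_\ell^{-1}$.

The module $H_r\otimes\overline\Q_p$ is a sum of representations $\rho_f$, each occurring once. Indeed, at $p$ the ordinary vectors form a line. At $\ell\mid M$, consider a function in the Kirillov model that has principal level $M$ and transforms by the primitive character $\psi$. It is supported on one prescribed coset of $1+M\Z_\ell$, and it is constant there.

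Define $\pi,\pi':Y_{r+1}\to Y_r$ by letting $\pi$ divide $E$ by $\langle p^rP\rangle$ and letting $\pi'$ multiply the level structure by $p$. Put $\Gamma_r=1+p^r\Z_p$. Hida's control theorem \cite{Hid86} says that $\tilde H_r$ is free over $\cO[\Gamma/\Gamma_r]$ and that $\pi^*$ identifies it with $\tilde H_{r+1}^{\Gamma_r}$. The usual proof works for all $p$. Freeness holds because $\Gamma/\Gamma_r$ acts freely on the affine curve $Y_r$ and $U$ kills $H^0(Y_r/\Gamma,\F)$. The second assertion holds because, between $Y_{r+1}/\Gamma_r$ and $Y_r$, the maps $\pi^*$ and $\pi'_*$ compose to $U$ in either order.

Call a cusp \emph{\'etale} if $P$ has order $p^r$ in the component group. On divisors supported at the other cusps, $U^r$ is divisible by $p$. An \'etale cusp is determined by the Weil pairing $e_M(e_1,e_2)$ and by the valuation $m:\langle e_1,e_2,P\rangle\twoheadrightarrow\Z/Mp^r$ on the Tate curve, taken up to sign. Thus $\Gamma/\Gamma_r\times\Delta$ acts freely on these cusps, where
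\[
\Delta=\bigl((\Z/M\bp)^\times/\pm1\bigr)\times\Gal(\Q(\mu_M)/\Q).
\]
Take limits under the norm maps $U^{-1}\pi'_*$. The residue map gives an exact sequence of finite free $\Lam$-modules
\[
0\to H\to\tilde H\xrightarrow{\dv}\cC\to0,
\]
in which $\cC$ is projective over $\Lam[\Delta]$ and $H_{\Gamma_r}=H_r$. A system of linear forms $\lambda_r$ on $\tilde H_r$ with $\lambda_{r+1}\pi^*=\lambda_r$ defines a $\Lam$-linear form
\begin{equation}\label{e:lift}
\tilde H\to\Lam,\qquad h\mapsto\varprojlim\sum_{a\in\Gamma/\Gamma_r}\lambda_r([a]^{-1}h_r)\,a .
\end{equation}

Over $K_\infty$, define an automorphism $w_r$ of $X_r$ by
\[
w_r(E,e_1,e_2,P)=(E/\langle P\rangle,\ \delta e_1,\ -\delta e_2,\ P'),\qquad e_M(e_1,e_2)^{p^{2r}\delta}=\zeta_M,\quad e_{p^r}(P,P')=\zeta_{p^r}.
\]
From the moduli description, $w_r$ conjugates $[a]$ and $n_j$ to their inverses and $U$ to its transpose. Also $\pi w_{r+1}=w_r\pi'$, and $gw_rg^{-1}=[g]w_r$ for $g\in G$. Let $(\ ,\ )$ be the Poincar\'e pairing. These relations show that the perfect pairings $(w_rh,U^{-r}h')$ on the $H_r$ assemble, by the formula \eqref{e:lift} in the second variable, into a perfect pairing
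\[
\langle\ ,\ \rangle:H\times H\to\Lam,\qquad\langle gh,gh'\rangle=\langle\kappa(g)[g]h,h'\rangle.
\]
The operators $[a]$ and $U$ are self-adjoint. By the Eichler--Shimura relation, so are the $T_\ell$.

\section{Ordinary pseudorepresentations}\label{s:ord}

We return to an arbitrary residual datum.

\subsection{The universal ring}\label{ss:def}
A pseudorepresentation is a continuous two-dimensional determinant in the sense of \cite{Che14}. It is given by its trace $T$ and its determinant $d$. We extend $T$ linearly to the group ring.

\begin{defn}\label{d:ord}
An \emph{ordinary pseudodeformation} is a deformation $(T,d)$ of $\Db$ with $T(c)=0$ and $d(c)=-1$, together with unramified lifts $\alpha_v$ of $\bar\alpha_v$ for $v\in\Sigma$. Putting $\beta_v=d\alpha_v^{-1}$, we require, for all $g\in G$ and $\sigma,\tau\in G_v$, that
\begin{enumerate}
\item $T(\sigma)=\alpha_v(\sigma)+\beta_v(\sigma)$, and
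\item $T\bigl(g(\sigma-\beta_v(\sigma))(\tau-\alpha_v(\tau))\bigr)=0$.
\end{enumerate}
\end{defn}

These conditions are closed, so they define a complete Noetherian local $\cO$-algebra $R$ \cite[\S3]{Che14}. It is a $\Lam$-algebra through $(d\kappa^{-1})|_\Gamma$. Conditions (1) and (2) hold for any representation having $\alpha_v$ as a quotient on $G_v$. Hence \S\ref{ss:hecke} and the Chebotarev theorem give a surjection $\phi:R\to\fH$ with $\phi(T(\Fr_\ell))=T_\ell$ and $\phi(\alpha_v(\Fr_v))=U_v$.

\subsection{Generators and relations}
Let $K_0$ be the field cut out by $\mu_{2p}$ and the two residual characters. Replace $G$ by the Galois group over $\Q$ of the maximal pro-$p$ extension of $K_0$ unramified outside $S$. Replace $G_v$ by the Galois group over $\Q_v$ of the maximal pro-$p$ extension of a completion of $K_0$. These quotients are finitely generated. The replacement does not change the deformations \cite[Lem.\ 3.8]{Che14}, or the cohomology of $p$-primary modules for the quotients \cite[7.5.8, 10.4.8]{NSW}.

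Choose generators $x_1,\dots,x_n$ of $G$. Let $\cF$ be the profinite group on $x_0,\dots,x_n$ with the single relation $x_0^2=1$, and map it onto $G$ by sending $x_0$ to $c$. For $v\in\Sigma$, choose a free profinite group $\cF_v$ on $x_{v,1},\dots,x_{v,n_v}$ mapping onto $G_v$, and lift $\cF_v\to G$ to the free group on $x_1,\dots,x_n$. Let $\cR$ and $\cR_v$ be the maximal abelian pro-$p$ quotients of the kernels of $\cF\to G$ and $\cF_v\to G_v$. For a finite $p$-primary module $\sM$, put
\[
\sC(G,\sM)=[\sM\to Z^1(\cF,\sM)\to\Hom_G(\cR,\sM)],
\]
in degrees $0,1,2$, and define $\sC(G_v,\sM)$ likewise. By inflation and restriction, the local complex computes $H^*(G_v,\sM)$. The global complex computes $H^0$, $H^1$ and $H^2_+=\ker(H^2(G,\sM)\to H^2(\mathbb R,\sM))$.

\begin{lem}
The module $\cR$ is free of rank $n-1$ over $\Z_p[[G]]$. The module $\cR_v$ is free over $\Z_p[[G_v]]$ of rank $n_v'$, where $n_v'=n_v-1$ for $v\ne p$ and $n_p'=n_p-2$.
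\end{lem}

\begin{proof}
By Poitou--Tate duality, $H^2(G,\sM)$ surjects onto $H^2(\mathbb R,\sM)$, which has order $|\sM^{c=1}|\,|\sM^{c=-1}|/|\sM|$. Also $|Z^1(\cF,\sM)|=|\sM|^n|\sM^{c=-1}|$. Tate's Euler characteristic formula now gives $|\Hom_G(\cR,\sM)|=|\sM|^{n-1}$. So this left exact functor is exact, and $\cR$ is projective. A projective module is determined by the numbers of its maps to simple modules, so $\cR$ is free of rank $n-1$. The local Euler characteristic formula gives the second statement in the same way.
\end{proof}

Choose words $\sr_k$ and $\sr_{v,j}$ representing bases of these modules.

\subsection{Equations and syzygies}
Let $V$ be the standard representation of $\GL_2$. Let $\cX_0$ be the affine space over $\Lam$ of matrices $\rho(x_0),\dots,\rho(x_n)\in\End V$ and scalars $\alpha_v(\Fr_v)$, $v\in\Sigma$. Let $\cP_0$ be its ring of conjugation invariants. This ring is finitely generated, and it is generated by the scalars and by traces and determinants of words. The algebra of equivariant maps $\cX_0\to\End V$ is finite over $\cP_0$ and is generated by the $\rho(x_i)$ \cite{Don92}. Apart from the scalars, $\cP_0$ represents determinants of the free algebra, by a theorem of Vaccarino \cite[Thm.\ 1.15]{Che14}.

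Let $\cP$ be the completion of $\cP_0$ at the residual datum, so that $\cP$ surjects onto $R$. Let $\cA$ be the base change to $\cP$ of the algebra of equivariant maps. It is profinite, so $\rho$ extends to a map from the free profinite group on the $x_i$ to $\cA^\times$. Put
\[
\cX=(\cX_0\otimes_{\cP_0}\cP)\times(\PP^1)^\Sigma,
\]
with tautological lines $L_v\subset V$. Define $\PGL_2$-equivariant bundles $\sM_v=\Hom(V,V/L_v)$ and
\[
\cE=\cO_\cX^3\oplus(\End V)^{n-1}\oplus\bigoplus_v\sM_v^{n_v},\qquad
\cG=\bigoplus_v\sM_v^{n_v'},\qquad\cL=\Hom(L_p,V/L_p).
\]
For $a\in\cA$, let $b(a)$ be the section of $\cL$ induced by $a$. Let $\gamma$ be a word mapping to a topological generator $[\gamma]$ of $\Gamma\subset G^{\mathrm{ab}}$. Let $s$ be the section of $\cE$ with components
\[
\tr\rho(x_0),\quad\det\rho(x_0)+1,\quad\det\rho(\gamma)-\kappa(\gamma)[\gamma],\quad
s_k=\rho(\sr_k)-1,\quad s_{v,i}=N_{v,i}\bmod L_v,
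\]
where $N_{v,i}=(\rho\alpha_v^{-1})(x_{v,i})-1$. Its zero scheme $\cZ$ parametrizes odd representations of $G$ with $G_v$-stable lines $L_v$ such that $G_v$ acts on $V/L_v$ by $\alpha_v$. In particular, $\cZ$ lies over $\Spec R$.

\begin{lem}\label{l:syz}
There is an equivariant map $\partial:\cE\to\cG$ with $\partial s=0$ and the following property. At points of $\cZ$ with values in a finite ring, its restriction $\partial'$ to the summands other than $\cO_\cX^3$ is the map
\[
\sC^2(G,\End V)\oplus\bigoplus_v\sC^1(G_v,\sM_v)\to\bigoplus_v\sC^2(G_v,\sM_v)
\]
given, up to signs, by restriction and the differential. At a point with values in a finite field, $\partial'$ is surjective if $\Sigma\ne S$. If $\Sigma=S$, its cokernel is dual to
\[
\{x\in\Hom_G(V,V(1)):xL_v=0\text{ for all }v\in S\}.
\]
\end{lem}

\begin{proof}
Work in $\cA$ modulo the first two components of $s$, where $\rho$ factors through $\cF$. Let $\mathfrak I$ be the ideal generated by $\rho(\sr)-1$ for $\sr\in\ker(\cF\to G)$. It lies in the radical, and $\sr\mapsto\rho(\sr)-1$ is a $G$-equivariant homomorphism $\cR\to\mathfrak I/\mathfrak I^2$. Hence the $s_k$ generate $\mathfrak I$. Moreover, if $\sr_{v,j}=\sum_k\lambda_k\sr_k$ in $\cR$, then
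\[
\rho(\sr_{v,j})-1=\sum_kA_k(s_k)
\]
for some $A_k\in\cA\otimes\cA^{\mathrm{op}}$ congruent to $\mathrm{Ad}\,\rho(\lambda_k)$ modulo $\mathfrak I$. On the other hand, write $\sr_{v,j}-1=\sum_i(x_{v,i}-1)a_i$ in $\Z_p[[\cF_v]]$. Then $\rho(\sr_{v,j})-1$ maps to $\sum_is_{v,i}\circ(\rho\alpha_v^{-1})(a_i)$ in $\sM_v$. Lift the first expression to $\cA$ and subtract the second. The resulting linear relation among the components of $s$ is the $(v,j)$-component of $\partial$, and it has the stated form on $\cZ$.

It follows that the cokernel of $\partial'$ is that of $H^2_+(G,\End V)\to\bigoplus_{v\in\Sigma}H^2(G_v,\sM_v)$. By Poitou--Tate duality, its dual consists of those $x\in H^0(G,(\End V)(1))$ that lie in $\sM_v^*(1)$ for $v\in\Sigma$ and vanish at the primes of $S\smallsetminus\Sigma$. Under the trace pairing, $\sM_v^*$ is the space of endomorphisms killing $L_v$.
\end{proof}

Let $\K$ be the Koszul--Tate complex \cite{Tat57} of $(s,\partial)$. Its term in cohomological degree $-m$ is
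\[
\K_m=\bigoplus_{i+2j=m}\wedge^i\cE^\vee\otimes\sD^j\cG^\vee,
\]
where $\sD^j$ is the divided power. It is acyclic off $\cZ$, and $\mathcal H^0(\K)=\cO_\cZ$. Where $\partial$ is surjective, $\K$ is quasi-isomorphic to the Koszul complex of $s$ regarded as a section of $\ker\partial$.

\section{Coherent cohomology and a numerical criterion}\label{s:coh}

In this section, cohomology on $\cX$ means cohomology of the stack $[\cX/\PGL_2]$. The cohomology of $\K$ is defined as the colimit over the subcomplexes $\K_{\le m}$.

\subsection{Invariant sections}

\begin{lem}\label{l:van}
For $e\in\{0,1\}$ and $a>m/2$, we have $H^a(\cX,\K_m\otimes\cL^e)=0$.
\end{lem}

\begin{proof}
By flat base change, and by Nakayama's lemma in each polynomial degree, we may work with the uncompleted space over $\F$. We use the theory of good filtrations \cite[II.4]{Jan03}. The modules $\mathrm{Sym}^kV$ and the coordinate ring of the space of matrices have good filtrations. Modules with good filtrations are acyclic and are closed under tensor products. Say that a complex has amplitude $\le a$ if it is quasi-isomorphic to a bounded complex of such modules in degrees $\le a$. Amplitudes add under tensor products.

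A module whose $\mathrm{SL}_2$-weights are at most $k$ has amplitude $\le k/2$. This follows by induction, because the simple module of highest weight $k$ embeds in $\mathrm{Sym}^kV$ with a cokernel whose weights are at most $k-2$. So $\sD^kV$ has amplitude $\le k/2$. The same bound holds for $\wedge^k\End V$, which has a good filtration unless $k=2$. Ignoring determinant twists, $\RG(\PP^1,L^k)$ is $\mathrm{Sym}^{-k}V$ for $k\le0$, zero for $k=1$, and $\sD^{k-2}V[-1]$ for $k\ge2$. Its amplitude is at most $\max(0,k/2)$.

Finally, $\K_m$ is a sum of tensor products of trivial factors, factors $\wedge^k\End V$ and $\wedge^kV\otimes L_v^k$ of degree $k$, and factors $\sD^kV\otimes L_v^k$ of degree $2k$. Also $\cL=L_p^{-2}$. Adding the amplitudes proves the lemma.
\end{proof}

\begin{prop}\label{p:global}
For $e=0,1$, the complex $\RG(\cX,\K\otimes\cL^e)$ has no cohomology in positive degrees. The module $\tilde R=H^0(\cX,\K)$ is a quotient of $\cP$, and $\cP\to R$ factors through it. The $\cP$-module $H^0(\cX,\K\otimes\cL)$ is generated by the $b(a)$, $a\in\cA$.
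\end{prop}

\begin{proof}
Lemma \ref{l:van} gives the vanishing, and shows that $H^0(\cX,\cL^e)$ surjects onto $H^0(\cX,\K\otimes\cL^e)$. The sections of $\cL$ on $\PP^1$ are the endomorphisms of $V$ modulo scalars. Since $H^1(\cX,\cO_\cX)=0$, the last statement follows.

The lemma also shows that the kernel of $\cP\to\tilde R$ is generated by the images of $H^0(\K_1)$ and $H^1(\K_2)$ under the first and second differentials of the hypercohomology spectral sequence. The first image is generated by the scalar components of $s$ and the elements $\tr(as_k)$, $a\in\cA$. These vanish in $R$. Only two kinds of summand of $\K_2$ can have nonzero $H^1$.

The first kind is $\wedge^2\End V$, belonging to a single $s_k$. Consider the Koszul complex of the tautological matrix $\mathsf m$ on $\cX\times\End V$. Our complex for $s_k$ is its pullback along the graph of $s_k$. The graph is a section of the projection, so pullback is surjective on $H^1(\wedge^2\End V)$. On $\cX\times\End V$, the second differential produces invariants that vanish at $\mathsf m=0$. By the description of the generators of the invariant ring, these lie in the ideal generated by $\det\mathsf m$ and traces of words containing $\mathsf m$. Their pullbacks vanish in $R$, because $\sr_k=1$ in $G$.

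The second kind is $\wedge^2(V^{n_v})\otimes(V/L_v)^{-2}$. Push the Koszul complex of $(s_{v,i})_i$ forward along the $v$-th factor $\PP^1$. The second differential becomes the first map of the Eagon--Northcott complex, which is given by the $2\times2$ minors of $(N_{v,1}|\cdots|N_{v,n_v})$. On invariants, its image is generated by $\det N_{v,i}$ and $\tr(a\,\mathrm{adj}(N_{v,i})N_{v,j})$, where $\mathrm{adj}(N)=\tr N-N$. These vanish in $R$ by conditions (1) and (2) of Definition \ref{d:ord}.
\end{proof}

\subsection{Reducible representations}
Let $\cW\subset\cX$ be the locus where $L_p$ is stable under all the $\rho(x_i)$. For $p\in J\subset\Sigma$, let $\Lam_J$ be the semilocal ring that classifies ordered pairs of characters $(\chi_1,\chi_2)$ of $G$ such that
\begin{itemize}
\item $\chi_1\oplus\chi_2$ lifts $\Db$ and $\chi_1\chi_2(c)=-1$;
\item $\chi_2|_{G_v}$ for $v\in J$, and $\chi_1|_{G_v}$ for $v\in\Sigma\smallsetminus J$, is an unramified lift of $\bar\alpha_v$.
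\end{itemize}
By class field theory, $\Lam_J$ is a direct factor, possibly zero, of the group ring over $\Lam$ of a finite abelian group.

\begin{prop}\label{p:local}
For $e=0,1$, the complex $\RG_\cW(\cX,\K\otimes\cL^e)$ has no cohomology in positive degrees. The $\Lam$-module $H^0_\cW(\cX,\K)$ has a finite filtration with the following graded pieces: for each $J$, a quotient of an ideal of $\Lam_J$; and, in the exceptional case only, a quotient of $\cO/2$.
\end{prop}

\begin{proof}
\emph{Step 1: weights.} Fix $L_p$ to be the first coordinate line. This replaces $\PGL_2$ by its upper triangular subgroup $B$. Grade $B$-modules by the torus, so that the lower left entry of a matrix is a function of weight $1$. The coordinate $u$ on the unipotent radical has weight $-1$. The groups $H^a(B,N)$ are computed by the weight zero part of the normalized cobar complex $N\otimes(u\cO[u])^{\otimes a}$. So if the weights of $N$ are at most $i$, then $H^a(B,N)=0$ for $a>i$, and $H^i(B,N)$ is a quotient of the weight space $N_i$.

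Stratify $\cW$ by the loci $\cW_J$ on which $L_v=L_p$ exactly for $v\in J$. It suffices to treat cohomology with supports in each stratum. The stratum is affine. In a neighbourhood it is cut out by $r=n+|J|$ coordinates $b_1,\dots,b_r$ of weight $1$: the $n+1$ lower left entries, and the slopes of the $L_v$ for $v\in J\smallsetminus\{p\}$. The other coordinates have weight $0$ or $-1$.

The non-equivariant local cohomology of the structure sheaf is thus a module $I$ in degree $r$, with weights at most $-r$. Its piece of weight $-r$ is free over the coordinate ring of the torus-fixed locus of $\cW_J$, with basis $\iota=(b_1\cdots b_r)^{-1}$. Functions of positive weight kill $\iota$. We must compute $\RG(B,C\otimes\cL^e)$, where $C=\K\otimes I[-r]$.

The bundles $\cE^\vee$ and $\cG^\vee$ have homogeneous bases with weights in $\{1,0,-1\}$. Let $\cE^\vee_+$ and $\cG^\vee_+$ be the spans of the basis vectors of weight $1$. Then
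\begin{equation}\label{e:count}
\rk\cE_+-\rk\cG_+=n-1+\sum_{v\in J}(n_v-n'_v)=r .
\end{equation}
The weights of $C^{-i}$ are at most $i$, and tensoring with $\cL$ lowers weights. This proves the vanishing. The weights of $C^{-i}$ are also bounded by $i/2$ plus a constant, so the cobar double complex has finitely many terms in each total degree. Therefore $H^0(B,C)$ is filtered by subquotients of the groups $H^i(B,H^{-i}C)$ for $i\ge0$.

The weight $i$ part of $C^{-i}$ is $\wedge^{r+i}\cE^\vee_+\otimes\iota$, and it consists of cycles. The boundaries formed from one basis vector of $\cE^\vee$ of weight $0$ impose the equations of $\cZ$ on the fixed locus. These equations define $\Lam_J$. The boundaries formed from one basis vector of $\cG^\vee_+$ impose the image of $\partial^\vee$. Hence
\begin{equation}\label{e:top}
H^i(B,H^{-i}C)\text{ is a quotient of }\wedge^{r+i}N_J,\qquad N_J=\mathrm{coker}(\cG_+^\vee\to\cE_+^\vee)\otimes\Lam_J .
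\end{equation}

Apply Lemma \ref{l:syz} at a closed point $(\bar\chi_1,\bar\chi_2)$ of $\Lam_J$. The cokernel of $\cE_+\to\cG_+$ is dual to the space of strictly upper triangular $x$ in that lemma. It is zero unless $J=\Sigma=S$ and $\bar\chi_2=\bar\kappa\bar\chi_1$. Outside this case, $N_J$ is free of rank $r$ by \eqref{e:count}, and so $H^0(B,C)$ is a quotient of $\Lam_J$.

\emph{Step 2: the remaining case, $i=0$.} Now $\chi_2$ is unramified at all primes, so it is trivial. Thus $\Lam_J=\cO[[\Pi]]$, where $\Pi$ is the maximal pro-$p$ quotient of $(\prod_{\ell\in S}\Z_\ell^\times)/\pm1$ and $\kappa\chi_1$ is the universal character. Let $\fa$ be the augmentation ideal. Consider the complex of $\Lam_J$-modules
\[
\mathsf T=[\Lam_J^r\xrightarrow{ds}\cE_+\xrightarrow{\partial}\cG_+]
\]
in degrees $1,2,3$, where $ds$ is the derivative in the directions $b_j$. By Lemma \ref{l:syz}, it is the mapping fibre of $\sC(G,\sM)\to\bigoplus_{v\in S}\sC(G_v,\sM)$ for $\sM=\Lam_J(\chi_1^{-1})$, with $\sC^0(G,\sM)$ cancelled against $\sC^0(G_p,\sM)$. Poitou--Tate duality gives $H^3(\mathsf T)=\Lam_J/\fa$. Modulo $\fa$ the coefficients become $\cO(1)$. So Kummer theory and the Hasse principle for the Brauer group give
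\begin{equation}\label{e:cft}
H^2(\mathsf T/\fa\mathsf T)\cong\Bigl(\prod_{v\in S}\Q_v^\times\Big/\Z[1/S]^\times\Bigr)\widehat\otimes\,\cO\cong\Pi\otimes\cO\cong\fa/\fa^2 .
\end{equation}

After removing an acyclic summand, $\mathsf T$ has the form $\Lam_J^r\xrightarrow{ds}E\xrightarrow{y}\Lam_J$, with $E$ free of rank $r+1$ and $y(E)=\fa$. Then $\wedge^rN_J$ is $E$ modulo the Koszul relations $y(e)e'-y(e')e$. Also $\wedge^{r+1}N_J=\cO$, and the higher exterior powers vanish. In $H^0(C)_0$ the image of $ds$ is killed as well, being spanned by the boundaries of $\wedge^{r+1}E^\vee\otimes\iota/b_j$.

We claim that the image of $ds$ generates the Koszul homology $H_1(y)$. There is an exact sequence
\[
0\to H_1(y)\to E/\fa E\to\fa/\fa^2\to0 .
\]
Only injectivity needs comment, and it does not depend on the chosen generators of $\fa$. Write $\Pi$ as a product of procyclic groups with generators $\gamma_i$, and use the elements $\gamma_i-1$. Then $H_1$ is free over $\cO$ on the norm elements of the finite factors, and these map to nonzero multiples of distinct basis vectors. Now the surjection $E/(\fa E+\mathrm{im}\,ds)\to\fa/\fa^2$ is an isomorphism, because its source and target are isomorphic by \eqref{e:cft}. This proves the claim. It follows that $H^0(C)_0$ is a quotient of $E/\ker y=\fa$. No differential leaves $H^0(B,H^0C)$, by the weight bound, so this is the contribution of $i=0$.

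\emph{Step 3: the remaining case, $i=1$.} By \eqref{e:top}, $H^1(B,H^{-1}C)$ is a quotient of $\cO$. For $z\in H^{-1}(C)_1$, the element $\rho(x_0)_{12}\,z$ has weight zero. Its coboundary is $\pm(\chi_1(c)-\chi_2(c))z\otimes u=\pm2z\otimes u$. So the group is a quotient of $\cO/2$. This is zero for odd $p$, and for $p=2$ we are in the exceptional case.
\end{proof}

\subsection{Duality}
The complement $\cX\smallsetminus\cW$ is a $\PGL_2$-torsor over a scheme $\tilde\cY$. Indeed, where $b(x_i)\ne0$, a generator $e$ of $L_p$ gives a basis $(e,\rho(x_i)e)$ that is unique up to a scalar. For $\Sigma=\{p\}$, the scheme $\tilde\cY$ is the geometric invariant theory quotient for the linearization $\cL$. In general it is a product of $\PP^1$-bundles over that quotient. So $\tilde\cY$ is the base change to $\cP$ of a projective $\cP_0$-scheme that is smooth over $\Lam$, of relative dimension $4n+2|\Sigma|+1$. Let $\cY\subset\tilde\cY$ be the image of $\cZ\smallsetminus\cW$, and put
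\[
\sA=\RG(\tilde\cY,\K),\qquad\sB=\RG(\tilde\cY,\K\otimes\cL).
\]
Let $\mathbb D$ be duality with respect to the base change to $\cP$ of the relative dualizing complex of $\cP_0/\Lam$. On bounded complexes whose cohomology is finite over $\Lam$, it is $\mathrm{RHom}_\Lam(-,\Lam)$ \cite{Har66}.

\begin{prop}\label{p:dual}
The complexes $\sA$ and $\sB$ have no cohomology in positive degrees, and $\mathbb D\sA\cong\sB$. The module $H^0(\sB)$ is generated by the $b(a)$, and there is an exact sequence
\begin{equation}\label{e:seq}
H^0_\cW(\cX,\K)\to\tilde R\to H^0(\sA)\to0 .
\end{equation}
If $R$ is finite over $\Lam$, then $H^0(\sA)$ is finite and free over $\Lam$.
\end{prop}

\begin{proof}
The vanishing, the generators and \eqref{e:seq} follow from Propositions \ref{p:global} and \ref{p:local}.

At a closed point of $\cY$, the line $L_p$ generates $V$ as a $G$-module. By Lemma \ref{l:syz}, $\partial$ is therefore surjective near $\cY$, and $\K$ is the Koszul complex of a section of $\ker\partial$. The rank of this bundle is $3+4(n-1)+2(|\Sigma|+1)$, which is the relative dimension. Since $\det\sM_v$ is the tangent bundle of the $v$-th factor $\PP^1$, there is an equivariant isomorphism on all of $\cX$,
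\begin{equation}\label{e:can}
\det\cE\otimes(\det\cG)^{-1}\otimes(\det T_\cX)^{-1}\otimes\det\mathfrak{pgl}_2\cong\cL .
\end{equation}
Here $T_\cX$ is the pullback of the tangent bundle of $\cX_0\times(\PP^1)^\Sigma$ over $\Lam$. We fix this isomorphism. Self-duality of the Koszul complex and Grothendieck duality for $\tilde\cY\to\Spec\cP$ give $\mathbb D\sA\cong\sB$.

The cohomology of $\sA$ is bounded, finite over $\cP$ and supported on $\Spec R$. If $R$ is finite over $\Lam$, then $\sA$ is a perfect complex of $\Lam$-modules. Both it and its dual lie in degrees $\le0$, so it is a free module in degree zero.
\end{proof}

\subsection{A numerical criterion}
Suppose now that $\Sigma=\{p\}\ne S$. Then $\partial$ is surjective on all of $\cZ$ by Lemma \ref{l:syz}, because a nonempty closed invariant subset meets the fibre over the closed point of $\cP$. Let $(\rho,L_p)$ be a point of $\cZ$ over a local ring, whose reduction has only scalar endomorphisms. The derivative
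\[
ds:T_\cX/\mathfrak{pgl}_2\to\ker\partial
\]
at this point is a map of free modules of equal rank. By \eqref{e:can}, its determinant is an element
\[
\Jac(\rho)\in\Hom(L_p,V/L_p),
\]
compatible with base change and conjugation. The cokernel $\Omega_\rho$ of the transpose of $ds$ represents first order deformations of $(\rho,L_p)$ relative to $\Lam$, up to isomorphism. In any basis, $\Jac(\rho)$ generates the Fitting ideal of $\Omega_\rho$.

\begin{thm}\label{t:crit}
Let $\ft\ne0$ be a reduced quotient of $R$ that is finite and torsion-free over $\Lam$. Suppose that the representation $(V_\p,L_\p)$ attached to each minimal prime $\p$ of $\ft$ is absolutely irreducible. Let
\[
\res:\bigoplus_\p\Hom(L_\p,V_\p/L_\p)\to Q
\]
be a $Q$-linear form with $\res(\ft\,b(g))\subset\Lam$ for all $g\in G$. Then there is an element $t\in\ft$ with the following properties.
\begin{enumerate}
\item If $\Jac(V_\p)\ne0$, then $\res(a\Jac(V_\p))=\pm\Tr_{k(\p)/Q}(at)$ for all $a\in k(\p)$.
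\item If $t$ is a unit, then $H^0(\sA)=\ft$ as quotients of $\cP$.
\end{enumerate}
\end{thm}

\begin{proof}
Each $(V_\p,L_\p)$ is a point of $\cY$. Evaluation at these points gives a surjection $H^0(\sA)\to\ft$, and it maps $H^0(\sB)$ onto $\sum_g\ft\,b(g)$. So $z\mapsto(a\mapsto\res(az))$ defines a map $H^0(\sB)\to\ft^*=\Hom_\Lam(\ft,\Lam)$. As $\sB$ lies in degrees $\le0$, we obtain a morphism $\sB\to\ft^*$ in the derived category of $\cP$-modules. The module $\ft^*$ is reflexive, hence free, over $\Lam$. Applying $\mathbb D$ gives a morphism $\ft^{**}\to\sA$. Let $\tilde t\in H^0(\sA)$ be the image of $1$, and let $t$ be its image in $\ft$.

The kernel of $\cP\to\ft$ kills $\tilde t$. If $t$ is a unit, then $\tilde t$ generates the cyclic module $H^0(\sA)$. This proves (2).

For (1), note that $\cY$ has a single point above $\p$, since $\alpha_p\ne\beta_p$ there. If $\Jac(V_\p)\ne0$, then the components of $s$ form a regular system of parameters at that point. So $\sA_\p=k(\p)$ and $\sB_\p=\Hom(L_\p,V_\p/L_\p)$. The duality isomorphism $\sB_\p\cong\Hom_Q(k(\p),Q)$ sends the Jacobian to the trace, up to sign \cite[III.9, (R6)]{Har66}. By construction, pairing with $\tilde t$ is the form $\res$. This proves (1).
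\end{proof}

\section{Siegel units and the criterion}\label{s:siegel}

In this section, $\Sigma=\{p\}$, $\Db=\bar\chi\oplus1$ and $\bar\alpha_p=1$. We take $S,M,\theta,\q_0,\ell_0$ as in Lemma \ref{l:aux}. Localize $H$, $\tilde H$ and $\cC$ at this residual datum, so that $R$ acts on them. Let $\cI$ be the kernel of the map $R\to\Lam$ given by $\chi\oplus1$ and $\alpha_p=1$.

\subsection{The Eisenstein class}
Let $\vartheta_E$ be Kato's function with divisor $\ell_0^2(0)-E[\ell_0]$ \cite[Prop.\ 1.3]{Kato}. It is even, and it is compatible with norms under isogenies of degree prime to $\ell_0$. Put $P_j=e_1+je_2+P$ and
\[
u_r=\sum_{j\bmod M}\ \sum_{a\in(\Z/M\bp)^\times/\pm1}\psi(j)\theta(a)\otimes\vartheta_E(aP_j)\ \in\ \cO\otimes\cO(Y_r)^\times,
\]
where $a$ is lifted using the decomposition in \S\ref{ss:iw}. The norm relation for the isogeny $E\to E/\langle p^rP\rangle$ shows that the $\Gamma_r$-norm of $u_{r+1}$ is $\pi^*u_r$. The norm relation for the dual of $E\to E/\langle p^{r-1}P\rangle$ shows that $Uu_r=u_r$. So the Kummer classes form a compatible system $\bu$. It is fixed by $G$, and $[a]\bu=\theta(a)\bu$ for $a\in(\Z/M\bp)^\times$. By the Eichler--Shimura relation, $\bu$ lies in $\tilde H$ and $\cI\bu=0$.

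On a Tate curve with parameter $q_E$, we have
\[
\vartheta_E(z)=q_E^{(\ell_0^2-1)/12}(-z)^{(\ell_0-\ell_0^2)/2}\,\frac{\vartheta_0(z)^{\ell_0^2}}{\vartheta_0(z^{\ell_0})},\qquad
\vartheta_0(z)=\prod_{k\ge0}(1-q_E^kz)\prod_{k\ge1}(1-q_E^kz^{-1}).
\]
Terms that depend only on $\ell_0aP_j$ cancel in $u_r$, because $\ell_0\mid M$ and $\psi$ is primitive. So, up to roots of unity and powers of the local parameter, the expansion of $u_r$ at any cusp is
\begin{equation}\label{e:exp}
\ell_0^2\sum_{j,a}\psi(j)\theta(a)\otimes\vartheta_0(aP_j).
\end{equation}

\begin{lem}\label{l:lambda}
There is a $\Lam$-linear form $\lambda:\tilde H\to\Lam$ with $\lambda(\bu)=1$ that kills $(\sigma-\alpha_p(\sigma))H$ for all $\sigma\in G_p$.
\end{lem}

\begin{proof}
Consider the Tate curve with $q_E=q^{Mp^r}$, $e_1+P=q$ and $e_2=\zeta_M$. It gives a point of $Y_r$ over $\cO_K[[q]][1/pq]$ for each large finite extension $K/\Q_p$. These points are compatible under $\pi$. The ring is a principal ideal domain with unit group $K^\times q^\Z(1+q\cO_K[[q]])$. Apply Kummer theory, take the coefficient of $q$ in the last factor, and pass to the limit. This gives $\cO$-linear maps $\tilde H_r\to\cO_{\mathbb C_p}$, compatible with $\pi^*$ and equivariant for an open subgroup of $G_p$.

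An open subgroup of inertia acts on $(\sigma-\alpha_p(\sigma))H_r$ by $\kappa$. So these maps kill that module, by Tate's theorem \cite{Tat67}. Compose them with an $\cO$-linear retraction $\cO_{\mathbb C_p}\to\cO$ and use \eqref{e:lift}. For $a\in(\Z/Mp^r)^\times$ we have $aP_j=q^a\zeta_M^{aj}$, which contributes to the coefficient of $q$ only when $a=\pm1$. By \eqref{e:exp}, the resulting form takes the value $-\ell_0^2\sum_j\psi(j)\zeta_M^j=-\ell_0^2M$ on $\bu$. This is a unit, and we divide by it.
\end{proof}

\begin{lem}\label{l:div}
We have $\dv\bu=\xi\bd$, where $\bd=\sum_{(a,\tau)\in\Delta}\theta(a)^{-1}[a]\tau\,\bd_0$ for some $\bd_0\in\cC$.
\end{lem}

\begin{proof}
The orders at a $\pi$-compatible system of \'etale cusps define a linear form by \eqref{e:lift}. Such forms are the coordinates on a free module that has $\cC$ as a summand. Fix one system, and put $m_1=m(e_1+P)$ and $m_2=m(e_2)$. Let $\epsilon$ be a nontrivial character of $\Gamma$ of conductor $p^r$, and put $\varrho=\theta\epsilon$. The value at $\epsilon$ of the corresponding coordinate of $\dv\bu$ is
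\[
\frac{\ell_0^2Mp^r}4\sum_{a\in(\Z/Mp^r)^\times}\sum_j\varrho(a)\psi(j)\,B_2\Bigl(\Bigl\{\frac{a(m_1+jm_2)}{Mp^r}\Bigr\}\Bigr).
\]
Insert $B_2(\{x\})=\frac1{2\pi^2}\sum_{k\ne0}k^{-2}e^{2\pi ikx}$. The sum over $j$ vanishes unless $akm_2\equiv p^r\bmod M$. This forces $k$ to be prime to $M$ and determines $a$ modulo $M$. The sum over $a$ modulo $p^r$ is a Gauss sum for the $p$-component $\varrho_p$. Up to a constant independent of $\epsilon$, the result is
\[
\varrho_p(M/m_1)\,\theta_M(p^r)\,p^r\,\tau(\varrho_p)\,\pi^{-2}\sum_{k\ge1,\ (k,Mp)=1}\varrho(k)^{-1}k^{-2}.
\]
By the functional equation, this is a constant times $\epsilon(\gamma')L(-1,\varrho)\prod_{\ell\mid M}(1-\ell^2\varrho(\ell))$ for a fixed $\gamma'\in\Gamma$. So the coordinate lies in $\Lam\cap\xi\Lam[1/p]=\xi\Lam$.

Finally, $\bd$ is an eigenvector for $\Delta$, with character $(a,\tau)\mapsto\theta(a)$, in the projective $\Lam[\Delta]$-module $\cC$. It therefore has the stated form.
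\end{proof}

Choose a lift $\tilde\bd\in\tilde H$ of $\bd$, and put $\bw=\bu-\xi\tilde\bd\in H$. Modulo $\xi H$, the element $\bw$ is fixed by $G$ and killed by $\cI$. Also $\lambda(\bw)\equiv1\bmod\xi$. For $D\in\cC$ with lift $\tilde D\in\tilde H$, define
\[
\Phi(D):G_\infty\to\Lam/\q_0=\cO,\qquad g\mapsto\langle(g-1)\tilde D,\bw\rangle .
\]
This does not depend on either lift, because $G_\infty$ preserves the pairing and fixes $\bw$ modulo $\xi$.

\begin{prop}\label{p:recip}
We have $\Phi(\bd)\in|\Delta|\,\cO\cdot(\zc\bmod\q_0)$.
\end{prop}

\begin{proof}
We first show that $\Phi(D)\in\cO\zc$ for every $D$. Let $\Theta_0=\Theta\bmod\q_0$. Fix $k$, and take $r$ so large that $\Theta_0\bmod p^k$ is trivial on $\Gamma_r$. The element
\[
f=\sum_{a\in\Gamma/\Gamma_r}\Theta_0(a)[a]^{-1}u_r\in\cO/p^k\otimes\cO(Y_r)^\times
\]
has divisor zero, by Lemma \ref{l:div}. So it defines a class $[f]$ in the \'etale cohomology of the complete curve $X_r$ over $K_\infty$. By the definition of the pairing,
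\[
\Phi(D)(g)\equiv\bigl((g-1)w_r\tilde D_r,[f]\bigr)\pmod{p^k}.
\]
The residue sequence is dual to the sequence for the cohomology of $X_r$ relative to the cusps. Hence the right side is, up to sign, the restriction of $[f]$ to the cusps, paired with the divisor $w_rD_r$. The restriction to a cusp is the Kummer character of the leading coefficient of $f$.

In \eqref{e:exp}, the leading coefficient of $\vartheta_0(aP_j)$ is a root of unity unless $P_j$ is itself a root of unity $\zeta$. In that case it is $1-\zeta^a$, and $\zeta$ has exact order $Mp^r$. Roots of unity have trivial Kummer character on $G_\infty$. So each leading coefficient gives an $\cO$-multiple of $\zc$ modulo $(\q_0,p^k)$. Letting $k$ grow proves that $\Phi(D)\in\cO\zc$.

We have $\Phi([a]D)=\theta(a)\Phi(D)$, because $[a]$ is self-adjoint. For $\tau\in G$, equivariance of the pairing gives $\Phi(\tau D)(g)=\chi(\tau)\Phi(D)(\tau^{-1}g\tau)$. This equals $\Phi(D)(g)$, by the equivariance of $\zc$. By Lemma \ref{l:div}, $\Phi(\bd)=|\Delta|\Phi(\bd_0)$.
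\end{proof}

\subsection{The Jacobian on the Eisenstein family}
Let $\rho_0=\bigl(\begin{smallmatrix}\chi&z_0\\0&1\end{smallmatrix}\bigr)$, with $L_p$ the first coordinate line. For each height one prime $\q$ it has a model over $\Lam_\q$ whose reduction is a nonsplit extension of distinct characters. These models differ by unipotent conjugation. So $\Jac(\rho_0)$ is given in the standard basis by a well-defined element $j_0\in\bigcap_\q\Lam_\q=\Lam$.

\begin{lem}\label{l:jac}
The element $j_0$ divides $|\Delta|\,\xi\xi'$ in $\Lam$.
\end{lem}

\begin{proof}
The valuation $\ord_\q j_0$ is the length of the module of first order deformations of $(\rho_0,L_p)$ with coefficients in $\cQ=Q/\Lam_\q$. The lower left entry of a deformation is a cocycle in $\cQ(\chi^{-1})$ that vanishes on $G_p$. Since $H^0(G_p,\cQ(\chi^{-1}))=0$, these cocycles inject into the group in Proposition \ref{p:iw}(1).

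If that entry vanishes, the diagonal entries are characters. The second is unramified at $p$, and their product is prescribed on $\Gamma$ and on $c$. So they are given by an element of $\Hom(\Delta,\cQ)$, which has length $\ord_\q|\Delta|$. If this element vanishes too, the deformation is determined by a class in $H^1(G,\cQ(\chi))/\cQ z_0$. Now apply Proposition \ref{p:iw}(2) and add the three bounds.
\end{proof}

\subsection{Evaluation at the crossing}
Let $\ft$ be the image of $R$ in $\End_\Lam(H)$. By \S\ref{ss:curves} it is reduced, finite and torsion-free over $\Lam$. Moreover $H\otimes Q=\bigoplus_\p V_\p$, and each $V_\p$ is absolutely irreducible.

\begin{thm}\label{t:cusp}
We have $H^0(\sA)=\ft$.
\end{thm}

\begin{proof}
Let $\bv\in H$ satisfy $\langle\bv,-\rangle=\lambda|_H$. For $\sigma\in G_p$, the adjoint of $\sigma-\alpha_p(\sigma)$ is $\beta_p(\sigma)-\sigma$. By Lemma \ref{l:lambda}, the form $\lambda$ kills $\bigoplus L_\p$, and $\bv$ lies in $\bigoplus L_\p$. So $\res(z)=\lambda(z\bv)$ is defined, and $\res(ab(g))=\lambda(ag\bv)\in\Lam$ for $a\in\ft$. The properties of $\bw$ show that the prime $x=\cI+\q_0R$ lies in the support of $H$. Let $t$ be given by Theorem \ref{t:crit}. It suffices to prove that its value $t(x)\in\cO$ is a unit.

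\emph{Step 1: the local ring.} Let $\hat\Lam$ be the completion of $\Lam_{\q_0}$; it has uniformizer $\xi$. Let $\ft_x$ and $H_x$ be the factors at $x$ of $\ft\otimes\hat\Lam$ and $H\otimes\hat\Lam$. Let $\fT$ be the image of $R\otimes\hat\Lam$ in $\ft_x\times\hat\Lam$, the second factor being the Eisenstein family. It is a local ring.

Over its total ring of fractions, let $\rho$ be the product of the representation on $H_x$ and $\rho_0$. Choose a basis $\mathbf e_1,\mathbf e_2$ of eigenvectors for $\sigma_0$, with $\mathbf e_1\in L_p$. The eigenvalues are distinct modulo $x$. So the diagonal entries of $\rho$ lie in $\fT$, and the off-diagonal entries span finite $\fT$-modules $B_{12}$ and $B_{21}$ \cite[\S1]{BC09}.

Modulo $B_{12}B_{21}$, the entry $\rho_{22}$ is a character unramified at $p$, so it has finite order. The character $\chi^{-1}\det\rho$ also has finite order. Both are trivial modulo $x$, and hence trivial, because $k(x)$ has characteristic zero. Therefore $B_{12}B_{21}=\cI\fT$.

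By \cite[Thm.\ 1.5.5]{BC09}, the space $\Hom(B_{12},k(x))$ embeds in $H^1(G,k(x)(\chi))$. Likewise $\Hom(B_{21},k(x))$ embeds in the space of classes in $H^1(G,k(x)(\chi^{-1}))$ that are trivial at $p$. By Proposition \ref{p:iw} and Lemma \ref{l:aux}, both modules are cyclic. Choose $g_0\in G_\infty$ with $z_0(g_0)\notin\q_0$. Then $\rho_{12}(g_0)$ generates the faithful module $B_{12}$. Rescale the basis so that $\rho_{12}(g_0)=1$.

Now $\rho$ is defined over $\fT$, its reduction is nonsplit, and $\cI\fT=B_{21}$ has a generator $y$. It follows that
\[
\ft_x=\hat\Lam[y]/(F),\qquad\fT=\hat\Lam[y]/(yF)
\]
for a distinguished polynomial $F$ of positive degree. The ring $\fT$ is generated over $\hat\Lam$ by invariants of $(\rho,L_p)$, so $\Omega_\rho$ surjects onto $\Omega_{\fT/\hat\Lam}$. Comparing Fitting ideals gives $\Jac(\rho)=\nu\cdot(yF)'$ for some $\nu\in\fT$. On the Eisenstein family $y=0$, this reads
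\begin{equation}\label{e:nu}
\nu(0)F(0)=j_0\,z_0(g_0).
\end{equation}
By Lemma \ref{l:jac}, the right side has valuation at most one. So $\nu$ is a unit and $F(0)$ is a uniformizer. Thus $\ft_x$ is a discrete valuation ring with uniformizer $y$, and over it $\Jac(\rho)=\nu yF'\ne0$.

\emph{Step 2: the value of $t$.} Replace $\bw$ by its component in the $\alpha_p(\sigma_0)$-eigenspace of $H_x$. This changes $\bw$ by an element of $\xi(H\otimes\hat\Lam)$, which amounts to another choice of $\tilde\bd$. Replace $\bv$ by its component in $H_x$. Then $\langle\bv,\bw\rangle\equiv1$, while $\langle yH_x,\bw\rangle\equiv0$, modulo $\xi$. So $\bv$ generates the $\ft_x$-module $H_x\cap L_p$.

Multiplying both basis vectors by one scalar, we may assume that $\mathbf e_1=\bv$. We have $(g_0-1)\bw\in\xi H_x$ and $\rho_{12}(g_0)=1$. Hence $\bw=\xi\eta\,\mathbf e_2$ with $\eta\in\ft_x$. The line through $\mathbf e_2$ is isotropic, by equivariance under $\sigma_0$. Since $(g_0-1)\bw=-\xi(g_0-1)\tilde\bd$, we obtain
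\begin{equation}\label{e:eta}
\Phi(\bd)(g_0)\equiv-\langle\eta\bv,\bw\rangle\equiv-\eta(x)\pmod\xi .
\end{equation}

Theorem \ref{t:crit}(1) says that $\lambda(a\nu yF'\mathbf e_2)=\pm\Tr(at)$ for all $a$ in the fraction field of $\ft_x$. Put $F_1=(F-F(0))/y$, so that $yF_1=-F(0)$ in $\ft_x$. Euler's formula for traces gives $\Tr(aF_1/F')\equiv a(x)\bmod\xi$ for $a\in\ft_x$. Therefore
\[
1\equiv\lambda(\bw)=\pm\Tr\Bigl(\frac{t\eta\xi}{\nu yF'}\Bigr)\equiv\pm\,t(x)\,\eta(x)\,\frac{\xi}{\nu(0)F(0)}\pmod\xi .
\]
By \eqref{e:eta} and Proposition \ref{p:recip}, we have $\eta(x)\equiv\mu\,|\Delta|\,\xi'z_0(g_0)$ for some $\mu\in\cO$. Substituting this and \eqref{e:nu} gives
\[
1=\pm\,t(x)\cdot\mu\cdot\Bigl(\frac{|\Delta|\,\xi\xi'}{j_0}\bmod\q_0\Bigr).
\]
By Lemma \ref{l:jac}, the last factor lies in $\cO$. So $t(x)$ is a unit.
\end{proof}

\section{Proof of the main theorem}

The residual datum is again arbitrary.

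\subsection{The cuspidal Hecke algebra}

\begin{thm}\label{t:fin}
The ring $R$ is finite over $\Lam$, and $H^0(\sA)=\h$.
\end{thm}

\begin{proof}
Forget the conditions at $\Sigma\smallsetminus\{p\}$, twist by a finite order character unramified at $p$, and enlarge $S$. This gives a datum to which \S\ref{s:siegel} applies; we mark its objects with a prime. By Theorem \ref{t:cusp}, Proposition \ref{p:local} and \eqref{e:seq}, the ring $\tilde R'$ is finite over $\Lam$. Hence so is its quotient $R'$. The ring $R$ is generated over $R'$ by the $\alpha_v(\Fr_v)$, which satisfy monic quadratic equations. So $R$ is finite over $\Lam$, and $H^0(\sA)$ is free by Proposition \ref{p:dual}.

Consider the proper $Q$-scheme $\cY_Q=\cY\otimes_\Lam Q$. A point of it over $\overline Q[\varepsilon]$ gives a point of $\cY'$. Its twisted pseudorepresentation therefore factors through the reduced ring $H^0(\sA')=\ft$. So the pseudorepresentation is constant in $\varepsilon$ and absolutely irreducible, and the representation is constant up to conjugation.

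The image of $R$ in $\overline Q$ is a domain that is finite over $\Lam$. Its points above finite order characters of $\Gamma$ are Zariski dense. By the control theorem and \S\ref{ss:hecke}, they are cuspidal eigenforms for $\h$. Hence $R\to\overline Q$ factors through $\h$, and $\alpha_v\ne\beta_v$ for each $v\in\Sigma$. The latter implies that $\alpha_v$ and $L_v$ are constant in $\varepsilon$ too.

Thus $\cY_Q$ is finite \'etale, and $H^0(\sA)\otimes Q$ is its coordinate ring. Since $H^0(\sA)$ is torsion-free, the map $\cP\to H^0(\sA)$ factors through $\h$. Conversely, every cuspidal eigenform defines a point of $\cY$, so $\cP\to\h$ factors through $H^0(\sA)$.
\end{proof}

\subsection{The full Hecke algebra}

\begin{proof}[Proof of Theorem A]
We have surjections $\tilde R\to R\to\fH\to\h$. Let $\mathfrak k$ be the kernel of the composite. By Theorem \ref{t:fin} and \eqref{e:seq}, it is a quotient of $H^0_\cW(\cX,\K)$. So it has a filtration as in Proposition \ref{p:local}.

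The points of $\Lam_J$ above nontrivial finite order characters of $\Gamma$ are Eisenstein series of weight two. Hence $R\to\Lam_J$ factors through $\fH$. At a $\overline Q$-point of $\Lam_J$, the character $\chi_1/\chi_2$ is ramified at $p$ and has infinite order on each $G_v$. The resulting point of $\fH$ therefore determines $J$ and $(\chi_1,\chi_2)$. It is reducible, so it is not a point of $\h$. It follows that $\ker(\fH\to\h)$ has rank at least $\sum_J\rk\Lam_J$.

This module is a quotient of $\mathfrak k$, whose rank is at most $\sum_J\rk\Lam_J$. So the ranks are equal, and the kernel of $\tilde R\to\fH$ is a torsion submodule of $\mathfrak k$. Equality also forces the graded piece of $\mathfrak k$ indexed by $J$ to have the rank of $\Lam_J$. That piece is a quotient of an ideal of $\Lam_J$, so it is torsion-free. Hence the kernel is zero if the datum is not exceptional, and it is a subquotient of $\cO/2$ if the datum is exceptional.

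It remains to prove that $\phi$ is not injective in the exceptional case. Take $\cO=\Z_2$. Over the local ring $\F_2[(\Z/2)^S]$, put $T=0$ and $d=1$, and let $\alpha_v(\Fr_v)$ be the $v$-th generator of the group. This is an ordinary pseudodeformation. If $\phi$ were injective, it would define a homomorphism on some $\fH_N$. The image of $T_k$ is then zero unless the prime-to-$S$ part of $k$ is a square, in which case it is the group element $(\ord_vk)_v$. Take the coefficient of the identity element, and lift the resulting linear form on $\fH_N$ to $\Z_2$. We obtain $f\in M_2(\Gamma_1(N),\Q_2)$ such that $f-a_0(f)$ has integral coefficients and
\[
f-a_0(f)\equiv h:=\sum_{k\ge1}q^{k^2}\pmod2 .
\]

Let $\mathbb V\subset\Z_2[[q]]$ be Katz's ring of $2$-adic modular functions, of a sufficiently divisible tame level \cite[Ch.\ V]{Katz}. It is saturated in $\Z_2[[q]]$, and it contains the classical forms with integral expansions, of any level at $2$. The group $\Z_2^\times$ acts on it by ring automorphisms, through the weight and the character at $2$. By the above, $h$ lies in $\mathbb V/2\subset\F_2[[q]]$.

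The square $(1+2h)^2$ of Jacobi's theta function has weight one and level $4$. So
\[
h^2+h=\frac{(1+2h)^2-1}4
\]
lies in $\mathbb V$, and $5\in\Z_2^\times$ sends it to $h^2+h+(1+2h)^2$. Let $h'\in\mathbb V/2$ be the image of $h$ under $5$. Then $(h'-h)^2+(h'-h)=1$ in $\F_2[[q]]$. Looking at constant terms shows that this is impossible.
\end{proof}

\section{Applications}

\subsection{The setting of Wake and Wang-Erickson}

\begin{cor}
Under the running assumptions of \cite[\S2.1]{WWE17}, the map $R^{\mathrm{ord}}_{\Db}\to\fH$ of that paper is an isomorphism, whether or not $X_\theta$ vanishes.
\end{cor}

\begin{proof}
Let $S$ be the set of primes dividing $Np$, and let $\Sigma=\{p\}$. After twisting by $\kappa$, the universal pseudorepresentation of \cite{WWE17} satisfies Definition \ref{d:ord}. So $R$ surjects onto $R^{\mathrm{ord}}_{\Db}$. For $\ell\mid N$, the residual characters differ on inertia and $\ell\not\equiv1\bmod p$. Hence every lift restricts to inertia at $\ell$ as the sum of their Teichm\"uller lifts. All eigenforms for our Hecke algebra therefore have tame level $N$ and belong to the component considered in \cite{WWE17}. By Theorem A, the map from $R$ onto that component is injective.
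\end{proof}

\subsection{Residually reducible modularity}

\begin{cor}
Let $p$ be any prime. Let $\rho:G_\Q\to\GL_2(\overline\Q_p)$ be continuous, odd, irreducible, residually reducible and ramified at finitely many primes. Suppose that $\rho|_{G_p}$ has an unramified quotient character. Then $\rho$ arises from an ordinary $p$-adic cuspidal eigenform. If $\det\rho$ is $\kappa^{k-1}$ times a finite order character, with $k\ge2$, then this form is classical.
\end{cor}

\begin{proof}
The representation defines a point of $\cY$ for $\Sigma=\{p\}$, and hence a point of $\h$ by Theorem \ref{t:fin}. The last assertion is Hida's control theorem \cite{Hid86,Hid88}.
\end{proof}

The classical case of this corollary is known \cite{SW99,Pan22,OAI26}. The proof above uses neither Taylor--Wiles systems nor base change.

\end{document}
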